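\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{mathptmx}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{thmAlfa}{Theorem}
\renewcommand{\thethmAlfa}{\Alph{thmAlfa}}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{remarks}[thm]{Remarks}

\def\N{{\mathbb N}}
\def\M{{\mathbb M}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\D{{\mathbb D}}
\def\cC{{\mathcal C}}
\def\cJ{{\mathcal J}}
\def\cN{{\mathcal N}}
\def\vp{\varepsilon}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spa}{\operatorname{span}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

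\title{Linear and metric minimality of Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every infinite-dimensional Banach space $X$, the Hilbert space $\ell_2$ is isometric to a quotient of a subspace of $X\oplus_2X^*$. If $X$ is reflexive, the Hilbert space can be taken of the same density as $X$. This is an infinite-dimensional counterpart of Milman's quotient of subspace theorem. It implies that a class of Banach spaces which is stable under subspaces, duals and finite sums either consists of finite-dimensional spaces or contains $\ell_2$.
In the second part we obtain an infinite-dimensional form of Dvoretzky's theorem which involves $X$ alone and needs no further hypothesis: the unit ball of $\ell_2$ is the image of a bounded convex subset of $X$ under a $\frac12$-H\"older affine map, and the exponent $\frac12$ is sharp. Finally, every infinite-dimensional $q$-uniformly convex space contains a bi-Lipschitz copy of the $\theta$-snowflake of the Hilbert space of the same density, for all $\theta<2/q$.
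\end{abstract}

\maketitle

\setcounter{tocdepth}{3}
\tableofcontents

\section{Introduction}\label{S:1}

Call a space $E$ \emph{minimal} for a class $\cC$ of Banach spaces if a copy of $E$ can be found in each member of $\cC$. Here a copy may be a subspace, a quotient of a subspace (a \emph{subquotient}), a coarsely embedded subset, and so on. Minimality is the counterpart, at the bottom of the embedding order, of the universality studied by Baudier, Lancien, Motakis and Schlumprecht in \cite{BLMS}. Indeed, $E$ is coarsely minimal for $\cC$ exactly when each member of $\cC$ is coarsely universal for the subsets of $E$.

For the class of all infinite-dimensional Banach spaces the obvious candidate is Hilbert space, and the local theory supports this guess. By Dvoretzky's theorem \cite{Dvo}, $\ell_2$ is finitely representable in every infinite-dimensional Banach space. By Milman's quotient of subspace theorem \cite{Mil}, every $n$-dimensional normed space has a subquotient of dimension at least $n/2$ whose distance to a Euclidean space is bounded by an absolute constant. The literal infinite-dimensional analogues of both statements fail already for $\ell_p$, $1<p\ne2<\infty$, and later work showed how badly they fail. Tsirelson's space $T^*$ \cite{Tsi} contains neither $c_0$ nor any $\ell_p$. The space of Gowers and Maurey \cite{GM} contains no unconditional basic sequence. Ferenczi \cite{Fer} built a reflexive space none of whose subquotients is the direct sum of two infinite-dimensional subspaces.

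The coarse category looked more promising for some time. Nowak \cite{Now} embedded $\ell_2$ coarsely into each $\ell_p$. Using the maps of Odell and Schlumprecht \cite{OS}, Ostrovskii \cite{Ost} extended this to all spaces with an unconditional basis and finite cotype. However, Baudier, Lancien and Schlumprecht \cite{BLS} proved that $\ell_2$ does not coarsely embed into $T^*$, and that its unit ball does not uniformly embed into $T^*$. After these counterexamples one may doubt that the following question has any positive answer.

\begin{prob}\label{P:1.1}
Can an infinite-dimensional Hilbert space, or its unit ball, be extracted from an arbitrary infinite-dimensional Banach space without forming ultrapowers or infinite sums?
\end{prob}

In the first part of this paper we answer Problem \ref{P:1.1} in the linear category. Milman's theorem does hold in infinite dimensions, even isometrically, once the space is paired with its dual.

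\begin{thmAlfa}\label{T:A}
Let $X$ be an infinite-dimensional Banach space. Then $\ell_2$ is isometric to a quotient of a subspace of $X\oplus_2X^*$. If $X$ is reflexive and has density $\kappa$, then so is $\ell_2(\kappa)$.
\end{thmAlfa}

The equality of densities plays the role of the proportional dimension in Milman's theorem. Theorem \ref{T:A} shows that $\ell_2$ is obtained from any infinite-dimensional space in finitely many steps, by taking duals, direct sums and subspaces (Corollary \ref{C:class}). It applies in particular to Ferenczi's space $X$, although all subquotients of $X$ and of $X^*$ are indecomposable.

The closest earlier result known to us concerns $X=\ell_p$. There an isomorphic version of Theorem \ref{T:A} can be read off from the real interpolation method \cite{LP}, which presents $\ell_2$ as a subquotient of $\ell_p(\ell_p)\oplus\ell_{p'}(\ell_{p'})$. That argument uses infinitely many independent copies of $X$ inside $X$, and a general space does not contain even two.

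The reflexive case of Theorem \ref{T:A} comes from a result on spaces which are isomorphic to their duals.

\begin{thmAlfa}\label{T:B}
Let $Z$ be an infinite-dimensional Banach space of density $\kappa$. Suppose that there is an isomorphism $T$ from $Z$ onto $Z^*$ such that $(Tz)(w)=(Tw)(z)$ for all $z,w\in Z$. Then $\ell_2(\kappa)$ is isomorphic to a quotient of a subspace of $Z$. If $T$ is an isometry, then $\ell_2(\kappa)$ is isometric to such a quotient.
\end{thmAlfa}

In the second part we remove $X^*$ from the picture and return to metric geometry. The Hilbert ball need not embed uniformly into $X$, but it is always a uniformly continuous \emph{affine} image of a convex subset of $B_X$. Below, $d_{\mathrm H}$ is the Hausdorff distance.

\begin{thmAlfa}\label{T:C}
Let $X$ be an infinite-dimensional Banach space. There exist a closed, convex and symmetric set $C\subset B_X$ and an affine map $A$ from $C$ onto $B_{\ell_2}$ such that
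\[
|Ax-Ay|\le 4\|x-y\|^{1/2}\qquad\text{for all }x,y\in C.
\]
Moreover, the fibers $C_u=A^{-1}(u)$ satisfy, for all $u,v\in B_{\ell_2}$,
\begin{equation}\label{E:fibers}
\tfrac1{16}|u-v|^2\le\dist(C_u,C_v)\le d_{\mathrm H}(C_u,C_v)\le4|u-v|.
\end{equation}
\end{thmAlfa}

No exponent larger than $\frac12$ works for all spaces (Proposition \ref{P:sharp}). By \eqref{E:fibers}, the Hilbert ball admits a bi-H\"older embedding with convex values into \emph{every} infinite-dimensional Banach space. Thus the negative result of \cite{BLS} can be read as the failure of a selection theorem in $T^*$.

When $X$ is uniformly convex, the construction behind Theorem \ref{T:A} gives single-valued maps, and these can be combined over all scales.

\begin{thmAlfa}\label{T:D}
Let $2\le q<\infty$ and let $X$ be an infinite-dimensional $q$-uniformly convex Banach space of density $\kappa$. For every $0<\theta<2/q$, the $\theta$-snowflake of $\ell_2(\kappa)$ admits a bi-Lipschitz embedding into $X$.
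\end{thmAlfa}

The threshold $2/q$ is optimal. It follows that an infinite-dimensional superreflexive space is coarsely and uniformly universal for the Hilbertian metric spaces whose density does not exceed its own (Corollary \ref{C:super}). Earlier embeddings of this kind relied on a lattice structure \cite{Now,Ost} or on complex interpolation \cite{Dah}. We do not settle the single-valued problem for spaces of finite cotype (Problem \ref{P:cotype}).

All four theorems come from one construction. Given a sequence $(p_n)$ of unit vectors in $\ell_2$, we choose, one index at a time, unit vectors $x_n\in X$ and norming functionals $x_n^*$ such that
\[
\tfrac12\big(x_m^*(x_n)+x_n^*(x_m)\big)=\la p_m,p_n\ra\qquad\text{for all }m,n.
\]
These equations are solved exactly, so no error accumulates, and $(p_n)$ can be taken dense in the unit sphere. Each step combines the intermediate value theorem with a form of the surjectivity theorem of Minty \cite{Min} and Rockafellar \cite{Roc} for monotone operators.

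\section{Preliminaries}\label{S:2}

\subsection{Subquotients and metric embeddings}
All Banach spaces are real. We write $B_X$ and $S_X$ for the closed unit ball and the unit sphere of $X$, and $\dens X$ for the least cardinality of a dense subset of $X$. The norm and the inner product of a Hilbert space are denoted by $|\cdot|$ and $\la\cdot,\cdot\ra$. A linear map $Q\colon Y\to H$ is a \emph{metric surjection} if it sends the open unit ball of $Y$ onto the open unit ball of $H$. In that case $H$ is isometric to $Y/\ker Q$. By the proof of the open mapping theorem, a contraction $Q$ between Banach spaces is a metric surjection as soon as $Q(B_Y)$ is dense in $B_H$.

For $0<\theta\le1$, the \emph{$\theta$-snowflake} of a metric space $(M,d)$ is $(M,d^\theta)$. A bi-Lipschitz embedding of this snowflake into $X$ is therefore a map $F\colon M\to X$ such that, for some $a,b>0$,
\[
a\,d(s,t)^\theta\le\|F(s)-F(t)\|\le b\,d(s,t)^\theta\qquad\text{for all }s,t\in M.
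\]
Such a map is both a coarse and a uniform embedding of $(M,d)$.

A Banach space $X$ is \emph{$q$-uniformly convex} if there is $c>0$ such that
\begin{equation}\label{E:uc}
\Big\|\frac{x+y}2\Big\|\le1-c\|x-y\|^q\qquad\text{for all }x,y\in B_X.
\end{equation}
These spaces are reflexive. By a theorem of Pisier \cite{Pis}, every superreflexive space has an equivalent norm which is $q$-uniformly convex for some $q<\infty$.

\subsection{Self-dual spaces and contact sets}
By a \emph{form} on a Banach space $Z$ we always mean a symmetric bilinear form $[\cdot,\cdot]$ such that $|[z,w]|\le\|z\|\,\|w\|$. It is not assumed to be positive. For $S\subset Z$ we put
\[
S^\perp=\{z\in Z:[z,s]=0\text{ for all }s\in S\}.
\]
A linear subspace $P$ is \emph{nonnegative} if $[y,y]\ge0$ for all $y\in P$. By Zorn's lemma each nonnegative subspace lies in a maximal one, and maximal nonnegative subspaces are closed. The \emph{contact set} of $Z$ is
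\[
\cJ(Z)=\{z\in Z:[z,z]=\|z\|^2\}.
\]
Expanding the form, we see that
\begin{equation}\label{E:monotone}
[z-w,z-w]\ge(\|z\|-\|w\|)^2\qquad\text{for all }z,w\in\cJ(Z).
\end{equation}

\begin{defin}
A Banach space $Z$ with a form is \emph{self-dual} if the map $T\colon z\mapsto[z,\cdot]$ is an isometry from $Z$ onto $Z^*$.
\end{defin}

These are the symmetrically self-dual Banach spaces of Simons \cite{Sim}. If $\iota\colon Z\to Z^{**}$ is the canonical map, the symmetry of the form reads $T^*\iota=T$. Hence a self-dual space is reflexive. By the Hahn--Banach theorem, $S^{\perp\perp}$ is the closed linear span of $S$ for every subset $S$ of a self-dual space.

Our main example is the \emph{double} $\D(X)$ of a Banach space $X$. It is the space $X\times X^*$ with
\[
\|(x,x^*)\|^2=\tfrac12\big(\|x\|^2+\|x^*\|^2\big),\qquad
\big[(x,x^*),(y,y^*)\big]=\tfrac12\big(x^*(y)+y^*(x)\big).
\]
It is isometric to $X\oplus_2X^*$, and it is self-dual when $X$ is reflexive. For $z=(x,x^*)$ we have $[z,z]=x^*(x)$, and
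\begin{equation}\label{E:contact}
z\in\cJ(\D(X))\quad\Longleftrightarrow\quad x^*(x)=\|x\|^2=\|x^*\|^2.
\end{equation}
So the contact set of $\D(X)$ is the graph of the duality map of $X$.

The next lemma reduces Theorem \ref{T:B} to its isometric case. Its proof is an averaging argument in the spirit of Asplund \cite{Asp}.

\begin{lem}\label{L:renorm}
Let $T$ be an isomorphism from $Z$ onto $Z^*$ such that $[z,w]:=(Tz)(w)$ is symmetric. Then $Z$ has an equivalent norm for which $(Z,[\cdot,\cdot])$ is self-dual.
\end{lem}

\begin{proof}
If $N$ is an equivalent norm on $Z$, then so is $N^\circ(z)=\sup\{[z,w]:N(w)\le1\}$. Put $N_0=\|T\|^{1/2}\|\cdot\|$, and let $\cN$ be the set of seminorms $N\le N_0$ such that $[z,w]\le N(z)N(w)$ for all $z,w$. Then $N_0\in\cN$. Each $N\in\cN$ satisfies $N\ge N_0^\circ$, so it is an equivalent norm, and $N^\circ\le N$. The pointwise infimum of a chain in $\cN$ belongs to $\cN$. Thus $\cN$ has a minimal element $N$.

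Let $N_1=\big(\frac12(N^2+(N^\circ)^2)\big)^{1/2}$. Then $N_1\le N$, and by symmetry and the Cauchy--Schwarz inequality,
\[
[z,w]\le\tfrac12\big(N(z)N^\circ(w)+N^\circ(z)N(w)\big)\le N_1(z)N_1(w).
\]
So $N_1\in\cN$, and $N_1=N$ by minimality. This means that $N^\circ=N$.
\end{proof}

\subsection{Hilbert reductions}
The subquotients that we construct are compatible with the form. This extra property is what we shall use in Sections \ref{S:4} and \ref{S:5}.

\begin{defin}
Let $Z$ be a Banach space with a form and let $H$ be a Hilbert space. A \emph{reduction of $Z$ onto $H$} consists of a closed subspace $Y\subset Z$ and a metric surjection $Q\colon Y\to H$ such that
\begin{equation}\label{E:reduction}
|Qy|^2=[y,y]\qquad\text{for all }y\in Y.
\end{equation}
\end{defin}

\begin{lem}\label{L:gram}
Let $(p_i)_{i\in I}$ be a dense family in $S_H$. Suppose that $(z_i)_{i\in I}$ is a family in $B_Z$ with $[z_i,z_j]=\la p_i,p_j\ra$ for all $i,j\in I$. Then $Z$ has a reduction onto $H$.
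\end{lem}

\begin{proof}
For a finite sum $y=\sum a_iz_i$ we have $|\sum a_ip_i|^2=[y,y]\le\|y\|^2$. Hence $z_i\mapsto p_i$ extends to a linear contraction $Q$ on the closed span $Y$ of the $z_i$, and \eqref{E:reduction} holds by continuity. The set $Q(B_Y)$ is convex and contains $0$ and all the $p_i$, so it is dense in $B_H$.
\end{proof}

\section{Linear minimality via indefinite inner products}\label{S:3}

In view of Lemma \ref{L:gram}, our task is to reproduce a prescribed Gram matrix with vectors from the contact set. In Section \ref{S:3.1} we show that in a self-dual space a partial solution can always be extended by one more vector, provided that some positive direction is still unused. We iterate this transfinitely in Section \ref{S:3.2} to prove Theorem \ref{T:B}. The double of a nonreflexive space is not self-dual, and in Section \ref{S:3.3} we get around this by performing each step in finite dimensions.

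\subsection{One-point extensions via a surjectivity lemma}\label{S:3.1}
Let $Z$ be self-dual and let $P$ be a maximal nonnegative subspace of $Z$. The form is positive semidefinite on $P$. After dividing out its kernel and completing, we obtain a Hilbert space $H_P$ and a linear map $\pi\colon P\to H_P$ with dense range such that $\la\pi y,\pi y'\ra=[y,y']$. For $u\in H_P$ let
\[
L_u=\{z\in Z:[z,y]=\la u,\pi y\ra\text{ for all }y\in P\}.
\]
Since $\|\pi\|\le1$, the Hahn--Banach theorem and self-duality show that $L_u$ is not empty. It is a translate of $L_0=P^\perp$, and $L_u-L_v\subset L_{u-v}$.

Part (ii) of the following lemma is a variant of the Minty--Rockafellar theorem \cite{Min,Roc}; see \cite{Sim} for that theorem in self-dual spaces. We give a direct proof.

\begin{lem}\label{L:minty}
With the notation above, the following hold.
\begin{enumerate}
\item[(i)] If $u\in H_P$ and $z\in L_u$, then $[z,z]\le|u|^2$.
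\item[(ii)] For every $u\in H_P$, the set $L_u\cap\cJ(Z)$ is not empty.
\item[(iii)] All elements of $L_u\cap\cJ(Z)$ have the same norm $\nu(u)$. The function $\nu$ is $1$-Lipschitz on $H_P$, and $\nu(0)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Assume that $[z,z]>|u|^2$. For $y\in P$ and $t\in\R$,
\[
[y+tz,y+tz]=|\pi y+tu|^2+t^2\big([z,z]-|u|^2\big)\ge0.
\]
By the maximality of $P$ we get $z\in P$. Then $\la\pi z,\pi y\ra=\la u,\pi y\ra$ for all $y\in P$, so $\pi z=u$ and $[z,z]=|u|^2$. This is a contradiction.

(ii) Consider the continuous function $\Psi(z)=\|z\|^2-[z,z]$ on the closed affine subspace $L_u$. By (i) with $u=0$ we have $[h,h]\le0$ for $h\in P^\perp$, so $\Psi$ is convex on $L_u$. By (i) again, $\Psi(z)\ge\|z\|^2-|u|^2$ on $L_u$. As $Z$ is reflexive, $\Psi$ attains its minimum over $L_u$ at some point $z$. Let
\[
\delta(h)=\lim_{t\downarrow0}\frac{\|z+th\|^2-\|z\|^2}{2t},\qquad h\in Z.
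\]
This is the directional derivative of a convex function, so it is sublinear. It satisfies $\delta(h)\le\|z\|\,\|h\|$ and $\delta(-z)=-\|z\|^2$. For $h\in P^\perp$, the inequality $\Psi(z+th)\ge\Psi(z)$ gives $[z,h]\le\delta(h)$.

By the Hahn--Banach theorem there is a linear functional $\varphi\le\delta$ on $Z$ which agrees with $[z,\cdot]$ on $P^\perp$. Then $\|\varphi\|\le\|z\|$ and $\varphi(z)\ge\|z\|^2$. Write $\varphi=[z',\cdot]$, where $\|z'\|\le\|z\|$. We have $z'-z\in P^{\perp\perp}=P$, and therefore
\[
0\le[z'-z,z'-z]=[z',z']-2\varphi(z)+[z,z]\le[z,z]-\|z\|^2.
\]
Hence $z\in\cJ(Z)$.

(iii) Let $z\in L_u\cap\cJ(Z)$ and $w\in L_v\cap\cJ(Z)$. Since $z-w\in L_{u-v}$, we deduce from \eqref{E:monotone} and (i) that
\[
(\|z\|-\|w\|)^2\le[z-w,z-w]\le|u-v|^2.
\]
So $\nu$ is well defined and $1$-Lipschitz. Finally, $0\in L_0\cap\cJ(Z)$.
\end{proof}

Lemma \ref{L:minty} lets us prescribe the pairings of a new contact vector with the vectors already chosen. Its norm may come out too small, and we use one extra direction to adjust it.

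\begin{prop}\label{P:extension}
Let $Z$ be self-dual and let $H$ be a Hilbert space. Let $(z_i)_{i\in I}$ in $Z$ and $(p_i)_{i\in I}$ in $H$ satisfy $[z_i,z_j]=\la p_i,p_j\ra$ for all $i,j\in I$. Assume that there is $w\in\{z_i:i\in I\}^\perp$ with $[w,w]>0$. Then for every $p\in H$ there is $z\in Z$ such that
\[
[z,z]=\|z\|^2=|p|^2\qquad\text{and}\qquad[z,z_i]=\la p,p_i\ra\quad\text{for all }i\in I.
\]
\end{prop}

\begin{proof}
The linear span of $w$ and the $z_i$ is nonnegative. Let $P$ be a maximal nonnegative subspace containing it. The families $(p_i)$ and $(\pi z_i)$ have the same Gram matrix. So there is a linear isometry $U$ from the closed span $H_0$ of the $p_i$ into $H_P$ with $Up_i=\pi z_i$. Its range is orthogonal to $\pi w$. Let $p'$ be the orthogonal projection of $p$ onto $H_0$, and put
\[
u_s=Up'+s\,\pi w,\qquad s\ge0.
\]
Every $z\in L_{u_s}$ satisfies
\[
[z,z_i]=\la Up',Up_i\ra=\la p,p_i\ra\quad(i\in I),\qquad[z,w]=s[w,w].
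\]
The second identity shows that $\nu(u_s)\ge s[w,w]/\|w\|$, which tends to infinity with $s$. On the other hand, $\nu(u_0)\le|u_0|\le|p|$. Since $\nu$ is continuous, $\nu(u_s)=|p|$ for some $s\ge0$. Any $z\in L_{u_s}\cap\cJ(Z)$ has the required properties.
\end{proof}

\subsection{Hilbertian subquotients of self-dual spaces}\label{S:3.2}
Call an infinite-dimensional self-dual space $Z$ \emph{ample} if for every $S\subset Z$ of cardinality less than $\dens Z$ there is $w\in S^\perp$ with $[w,w]>0$.

\begin{lem}\label{L:ample}
An infinite-dimensional self-dual space is ample for at least one of the two forms $[\cdot,\cdot]$ and $-[\cdot,\cdot]$. If $X$ is reflexive and infinite-dimensional, then $\D(X)$ is ample.
\end{lem}

\begin{proof}
Suppose that $Z$ is ample for neither form. Taking the union of two witnesses, we get a set $S$ of cardinality less than $\dens Z$ such that $[w,w]=0$ for all $w\in S^\perp$. Let $F$ be the closed span of $S$. By polarization, $S^\perp\subset S^{\perp\perp}=F$. By self-duality, $Z/S^\perp$ is isometric to $F^*$. If $S$ is finite, it follows that $Z$ is finite-dimensional. If $S$ is infinite, then $\dens F^*=\dens F\le\#S$ because $F$ is reflexive, and so $\dens Z\le\#S$. Both conclusions are absurd.

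The map $(x,x^*)\mapsto(x,-x^*)$ is a linear isometry of $\D(X)$ onto itself which changes the sign of the form. So $\D(X)$ is ample for both forms.
\end{proof}

\begin{prop}\label{P:ample}
An ample self-dual space of density $\kappa$ has a reduction onto $\ell_2(\kappa)$.
\end{prop}

\begin{proof}
Let $Z$ be such a space and let $(p_\alpha)_{\alpha<\kappa}$ be dense in the unit sphere of $\ell_2(\kappa)$. We choose $z_\alpha\in S_Z$ by transfinite recursion so that $[z_\alpha,z_\beta]=\la p_\alpha,p_\beta\ra$ whenever $\beta\le\alpha$. At stage $\alpha$, fewer than $\kappa$ vectors have been chosen. Since $Z$ is ample, Proposition \ref{P:extension} applies to them with $p=p_\alpha$ and provides $z_\alpha$. We conclude by Lemma \ref{L:gram}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:B}]
Put $[z,w]=(Tz)(w)$. If $T$ is an isometry, then $Z$ is self-dual. Otherwise it becomes so after the renorming of Lemma \ref{L:renorm}. By Lemma \ref{L:ample} we may assume that $Z$ is ample, replacing $T$ by $-T$ if necessary. Now apply Proposition \ref{P:ample}.
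\end{proof}

\subsection{Hilbertian subquotients of $X\oplus X^*$}\label{S:3.3}
Since $\D(X)$ is isometric to $X\oplus_2X^*$, the following statement contains Theorem \ref{T:A}.

\begin{thm}\label{T:reduction}
For every infinite-dimensional Banach space $X$, the double $\D(X)$ has a reduction onto $\ell_2$. If $X$ is reflexive and has density $\kappa$, then $\D(X)$ has a reduction onto $\ell_2(\kappa)$.
\end{thm}

\begin{proof}
If $X$ is reflexive, then $\dens\D(X)=\dens X$, and the second assertion follows from Lemma \ref{L:ample} and Proposition \ref{P:ample}.

Now let $X$ be arbitrary and let $(p_n)_{n\ge1}$ be dense in $S_{\ell_2}$. Let $n\ge0$, and assume that we have unit vectors $z_i=(x_i,x_i^*)$ in $\D(X)$, for $1\le i\le n$, such that $[z_i,z_j]=\la p_i,p_j\ra$. Choose a subspace $E\subset X$ of dimension $n+1$ which contains $x_1,\dots,x_n$, and put
\[
\tilde z_i=(x_i,x_i^*|_E)\in\D(E).
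\]
The space $\D(E)$ is self-dual, and $[\tilde z_i,\tilde z_j]=[z_i,z_j]$. Any inner product on $E$ defines an isomorphism from $E$ onto $E^*$, and the form is positive definite on its graph. This graph has dimension $n+1$, so it contains a nonzero vector $w\in\{\tilde z_1,\dots,\tilde z_n\}^\perp$.

By Proposition \ref{P:extension} there is $\tilde z=(x,\xi)\in\D(E)$ such that $[\tilde z,\tilde z]=\|\tilde z\|^2=1$ and $[\tilde z,\tilde z_i]=\la p_{n+1},p_i\ra$ for $i\le n$. Extend $\xi$ to a functional $x^*\in X^*$ of the same norm, and set $z_{n+1}=(x,x^*)$. Then $\|z_{n+1}\|=1$. The pairings of $z_{n+1}$ with $z_1,\dots,z_{n+1}$ only involve the values of the functionals on $E$. Hence $[z_{n+1},z_i]=\la p_{n+1},p_i\ra$ for all $i\le n+1$. This completes the induction, and Lemma \ref{L:gram} applies.
\end{proof}

\begin{cor}\label{C:class}
Let $\cC$ be an isomorphism-invariant class of Banach spaces which is stable under taking closed subspaces, duals and finite direct sums. If $\cC$ contains an infinite-dimensional space, then it contains $\ell_2$.
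\end{cor}

\begin{proof}
Let $X\in\cC$ be infinite-dimensional. By Theorem \ref{T:A} there are a closed subspace $Y$ of $X\oplus_2X^*$ and a metric surjection $Q\colon Y\to\ell_2$. Then $Y^*\in\cC$, and $Q^*$ embeds $\ell_2$ isometrically into $Y^*$.
\end{proof}

\begin{remarks}
(1) None of the three operations in Corollary \ref{C:class} can be omitted. Let $1<p\neq2<\infty$. Without duals, consider the subspaces of $\ell_p$. Without sums, consider the subquotients of $\ell_p$ together with those of $\ell_{p'}$ (see \cite{JZ}). Without subspaces, consider the single space $\ell_p\oplus\ell_{p'}$.

(2) For every infinite-dimensional $X$, the space of compact operators on $X$ has a subquotient isomorphic to $\ell_2$. Indeed, fix $e\in X$ and $e^*\in X^*$ with $e^*(e)=1$, and let $X_0=\ker e^*$. The operators $e^*(\cdot)x+x^*(\cdot)e$, where $x\in X_0$ and $x^*(e)=0$, form a subspace isomorphic to $X_0\oplus X_0^*$.
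\end{remarks}

If $X$ is isomorphic to $X^*$ in any way, Theorem \ref{T:A} shows that $\ell_2$ is isomorphic to a subquotient of $X\oplus X$. We do not know whether one copy of $X$ suffices without the symmetry assumption of Theorem \ref{T:B}.

\begin{prob}
Does every infinite-dimensional Banach space which is isomorphic to its dual have a subquotient isomorphic to $\ell_2$?
\end{prob}

\section{Affine minimality and set-valued embeddings}\label{S:4}

We now pass from $\D(X)$ to $X$. By \eqref{E:reduction}, the image of a pair $(x,x^*)$ under a reduction depends only on $x$. The functional $x^*$ is needed only to control the modulus of continuity.

\begin{proof}[Proof of Theorem \ref{T:C}]
Let $Q\colon Y\to\ell_2$ be a reduction of $\D(X)$, as given by Theorem \ref{T:reduction}. If $(x,x^*)\in2B_Y$, then $\|x\|$ and $\|x^*\|$ are at most $\sqrt8$. So
\[
K_0=\big\{x/\sqrt8:(x,x^*)\in2B_Y\text{ for some }x^*\big\}
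\]
is a convex symmetric subset of $B_X$. For $(x,x^*)$ and $(y,y^*)$ in $2B_Y$, \eqref{E:reduction} gives
\[
|Q(x,x^*)-Q(y,y^*)|^2=(x^*-y^*)(x-y)\le16\,\Big\|\frac{x-y}{\sqrt8}\Big\|.
\]
Hence $A(x/\sqrt8)=Q(x,x^*)$ defines an odd affine map on $K_0$, and
\begin{equation}\label{E:holder}
|Aa-Ab|\le4\|a-b\|^{1/2}
\end{equation}
for all $a,b\in K_0$. It extends, with the same properties, to the closure $K$ of $K_0$. Since $Q$ is a metric surjection, $A(K)$ contains $\frac32B_{\ell_2}$. Therefore $C=\{a\in K:|Aa|\le1\}$ is closed, convex and symmetric, and $A(C)=B_{\ell_2}$.

The first inequality in \eqref{E:fibers} follows from \eqref{E:holder}, and the second is trivial. For the third, let $u\ne v$ in $B_{\ell_2}$ and let $a\in C_u$. Choose $b\in K$ with
\[
Ab=v+\frac{v-u}{2|v-u|},\qquad\text{and put}\qquad t=\frac{|v-u|}{|v-u|+\frac12}.
\]
The point $a'=(1-t)a+tb$ belongs to $K$ and satisfies $Aa'=v$. So $a'\in C_v$, and $\|a-a'\|\le2t\le4|u-v|$.
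\end{proof}

For reflexive $X$ the same proof gives Theorem \ref{T:C} with $\ell_2(\dens X)$ in place of $\ell_2$. Letting $p$ tend to $1$ in the next proposition shows that the exponent $\frac12$ cannot be improved.

\begin{prop}\label{P:sharp}
Let $1<p\le2$ and let $C$ be a bounded convex subset of $\ell_p$. Suppose that $A$ is an affine map from $C$ onto $B_{\ell_2}$ such that $|Ax-Ay|\le M\|x-y\|^\alpha$ for some $M,\alpha>0$. Then $\alpha\le p/2$.
\end{prop}

\begin{proof}
We may assume that $C$ is closed, hence weakly compact. Being continuous and affine, $A$ is continuous for the weak topologies. Define a bounded function on $B_{\ell_2}$ by
\[
\psi(u)=\min\{\|x\|^p:x\in C,\ Ax=u\}.
\]
Let $(e_n)$ be the unit vector basis of $\ell_2$. Let $\vp>0$, and let $u$ be finitely supported with $|u|^2+\vp^2\le1$. For $n$ beyond the support of $u$, pick $x_n\in C$ with $Ax_n=u+\vp e_n$ and $\|x_n\|^p=\psi(u+\vp e_n)$. Along a subsequence, $(x_n)$ converges weakly to some $x\in C$. Then $Ax=u$, so $\|x_n-x\|\ge(\vp/M)^{1/\alpha}$. In $\ell_p$ we have $\|x_n\|^p-\|x\|^p-\|x_n-x\|^p\to0$ along this subsequence. Thus, for some $n$ beyond the support of $u$,
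\[
\psi(u+\vp e_n)\ge\psi(u)+\tfrac12(\vp/M)^{p/\alpha}.
\]
Apply this $k$ times with $\vp=k^{-1/2}$, starting from $u=0$. Since $\psi$ is bounded, $k^{1-p/(2\alpha)}$ stays bounded as $k\to\infty$. Hence $\alpha\le p/2$.
\end{proof}

\begin{remark}
By \eqref{E:fibers}, a uniformly continuous selection of $u\mapsto C_u$ would be a uniform embedding of $B_{\ell_2}$ into $X$. For $X=T^*$ there is no such embedding \cite[Corollary B]{BLS}. So the fibers in Theorem \ref{T:C} cannot in general be reduced to points.
\end{remark}

\section{Universality properties of superreflexive spaces}\label{S:5}

In a uniformly convex space the form controls the norm on the contact set. A reduction therefore yields a bi-H\"older embedding of the Hilbert sphere. The usual way of passing from the sphere to the whole space is to take a direct sum over all scales, but this is not available in a hereditarily indecomposable space. We keep the scales apart by means of a decreasing chain of subspaces instead.

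\subsection{Bi-H\"older embeddings of spheres}

\begin{lem}\label{L:sphere}
Let $V$ be a Banach space satisfying \eqref{E:uc}. Let $W\subset V$ be a closed subspace such that $V/W$ is infinite-dimensional and has density $\kappa$, and let $H=\ell_2(\kappa)$. Then there is a map $f\colon S_H\to S_V$ such that, for all $u,v\in S_H$,
\[
\tfrac12|u-v|^2\le\dist\big(f(u)-f(v),W\big)\le\|f(u)-f(v)\|\le(4c)^{-1/q}|u-v|^{2/q}.
\]
\end{lem}

\begin{proof}
The space $V/W$ is reflexive, so $\D(V/W)$ has a reduction $Q\colon Y\to H$ by Theorem \ref{T:reduction}. As $B_Y$ is weakly compact, $Q(B_Y)=B_H$. For each $u\in S_H$ choose $z_u=(\bar x_u,x_u^*)\in B_Y$ with $Qz_u=u$. Then $[z_u,z_u]=1$, so $z_u$ lies in the contact set. By \eqref{E:contact},
\[
x_u^*(\bar x_u)=\|\bar x_u\|=\|x_u^*\|=1.
\]
Using reflexivity again, lift $\bar x_u$ to a vector $f(u)\in S_V$. We regard $x_u^*$ as a norm-one functional on $V$ which vanishes on $W$. Applying \eqref{E:reduction} to $z_u-z_v$, we get
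\begin{equation}\label{E:pairing}
(x_u^*-x_v^*)\big(f(u)-f(v)\big)=|u-v|^2.
\end{equation}
This gives the first inequality, and the second is trivial. Since $x_u^*(f(u))=x_v^*(f(v))=1$, \eqref{E:pairing} is equivalent to
\[
(x_u^*+x_v^*)\big(f(u)+f(v)\big)=4-|u-v|^2.
\]
So $\frac12\|f(u)+f(v)\|\ge1-\frac14|u-v|^2$, and the third inequality follows from \eqref{E:uc}.
\end{proof}

\begin{lem}\label{L:chain}
Let $X$ be an infinite-dimensional reflexive space of density $\kappa$. There are closed subspaces $(X_n)_{n\in\Z}$ of $X$ such that, for every $n$, $X_{n+1}\subset X_n$ and $X_n/X_{n+1}$ is infinite-dimensional of density $\kappa$.
\end{lem}

\begin{proof}
We choose a biorthogonal system $(e_\alpha,e_\alpha^*)_{\alpha<\kappa}$ by transfinite recursion. At stage $\alpha$, Lemma \ref{L:ample} gives a pair $(e_\alpha,e_\alpha^*)\in\D(X)$ with $e_\alpha^*(e_\alpha)=1$ which is orthogonal to $(e_\beta,0)$ and $(0,e_\beta^*)$ for all $\beta<\alpha$.

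Partition $\kappa$ into sets $(\Gamma_n)_{n\in\Z}$ of cardinality $\kappa$, and let $X_n$ be the closed span of $\{e_\alpha:\alpha\in\bigcup_{m\ge n}\Gamma_m\}$. The pairs indexed by $\Gamma_n$ induce a biorthogonal system of cardinality $\kappa$ in $X_n/X_{n+1}$. If we rescale it so that the functionals have norm one, its vectors become $1$-separated. Hence this quotient is infinite-dimensional and has density $\kappa$.
\end{proof}

\subsection{Snowflake embeddings of Hilbert spaces}
We follow Assouad's method \cite{Ass} of summing over lacunary scales. As in \cite{Now}, each scale is first mapped to the sphere with a Gaussian kernel.

\begin{proof}[Proof of Theorem \ref{T:D}]
Let $H=\ell_2(\kappa)$. By Schoenberg's theorem \cite{Sch}, there is a map $G$ from $H$ into the unit sphere of a Hilbert space such that
\[
|G(p)-G(p')|^2=2\big(1-e^{-|p-p'|^2}\big).
\]
The closed span of $G(H)$ has density at most $\kappa$, so we may assume that $G$ takes its values in $S_H$. Note that $|G(p)-G(p')|^2\le2|p-p'|^2$, and that $|G(p)-G(p')|\ge1$ when $|p-p'|\ge1$.

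Let $(X_n)_{n\in\Z}$ be as in Lemma \ref{L:chain}. Let $f_n\colon S_H\to S_{X_n}$ be given by Lemma \ref{L:sphere}, with $V=X_n$ and $W=X_{n+1}$. Put $\beta=2/q$ and $M=(2c)^{-1/q}$, and choose $\lambda$ so that $\lambda^\theta=9$. For $p\in H$ define
\[
g_n(p)=f_n\big(G(\lambda^{-n}p)\big)-f_n\big(G(0)\big),\qquad F(p)=\sum_{n\in\Z}\lambda^{\theta n}g_n(p).
\]
We have
\begin{equation}\label{E:scale}
\|g_n(p)-g_n(p')\|\le\min\big\{2,\ M\lambda^{-\beta n}|p-p'|^\beta\big\}.
\end{equation}
Since $g_n(0)=0$ and $0<\theta<\beta$, the series defining $F$ converges absolutely.

Let $t=|p-p'|>0$, and let $m\in\Z$ be such that $\lambda^m\le t<\lambda^{m+1}$. By \eqref{E:scale},
\[
\|F(p)-F(p')\|\le2\sum_{n\le m}\lambda^{\theta n}+Mt^\beta\sum_{n>m}\lambda^{(\theta-\beta)n}\le\Big(\frac94+\frac M{1-\lambda^{\theta-\beta}}\Big)t^\theta.
\]

For the lower estimate we work modulo $X_{m+1}$, which contains all the terms of index $n>m$. Since $\lambda^{-m}t\ge1$, Lemma \ref{L:sphere} gives
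\[
\dist\big(g_m(p)-g_m(p'),X_{m+1}\big)\ge\tfrac12.
\]
The terms of index $n<m$ contribute at most $2\sum_{n<m}\lambda^{\theta n}=\frac14\lambda^{\theta m}$. Therefore
\[
\|F(p)-F(p')\|\ge\dist\big(F(p)-F(p'),X_{m+1}\big)\ge\frac14\lambda^{\theta m}\ge\frac{t^\theta}{36}.\qedhere
\]
\end{proof}

Together with Pisier's renorming theorem, Theorem \ref{T:D} gives the following.

\begin{cor}\label{C:super}
Let $X$ be an infinite-dimensional superreflexive Banach space, and let $M$ be a subset of a Hilbert space with $\dens M\le\dens X$. Then $M$ admits an embedding into $X$ which is both coarse and uniform.
\end{cor}

\begin{remark}
The range of $\theta$ in Theorem \ref{T:D} cannot be extended beyond $2/q$, as the $q$-uniformly convex space $\ell_q$ shows; compare \cite{Bau}. Equip the set $[\N]^k$ of increasing $k$-tuples with the Hamming metric. By \cite{KR}, for every Lipschitz map $f\colon[\N]^k\to\ell_q$ there is an infinite set $\M\subset\N$ such that $f([\M]^k)$ has diameter at most $3\Lip(f)k^{1/q}$. Let $F$ be a bi-Lipschitz embedding of the $\theta$-snowflake of $\ell_2(\N\times\N)$ into $\ell_q$. Taking $f(n_1,\dots,n_k)=F(\sum_{i\le k}e_{(i,n_i)})$, we get $k^{\theta/2}=O(k^{1/q})$, that is, $\theta\le2/q$.

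For $q=2$ the endpoint must also be excluded. If $1<p<2$, then $\ell_p$ is $2$-uniformly convex, but by G\^ateaux differentiability it contains no bi-Lipschitz copy of $\ell_2$ (see \cite[Chapter 7]{BL}).
\end{remark}

Uniform convexity entered the proof of Theorem \ref{T:D} only through reflexivity and the upper estimate in Lemma \ref{L:sphere}. We have no substitute for that estimate under weaker local assumptions, and our method leaves the following question open.

\begin{prob}\label{P:cotype}
Does $\ell_2$ coarsely embed into every infinite-dimensional Banach space of finite cotype, or at least into every such space of nontrivial type?
\end{prob}

\end{document}
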